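\documentclass[12pt,leqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\Crit}{\mathcal S}
\newcommand{\Cum}{\mathcal C}
\newcommand{\ii}{\mathrm i}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Non-integrable Ising models on a torus]{Universality of the torus partition function in non-integrable Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the square lattice Ising model with a small even perturbation of finite range, of either sign and with no symmetry other than translation invariance. We prove that its critical partition function on a large torus, divided by the bulk factor, converges to the modular invariant partition function of the $c=\frac12$ conformal field theory. This settles the torus case of a problem of Giuliani; previously, only the leading coefficient for infinitely long tori was known. We also compute the finite-size scaling function in the critical window and the multi-point energy correlations. For the next-nearest-neighbor model, we deduce that the spectrum of the transfer matrix converges to the conformal one.

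Following Izyurov, Kemppainen and Tuisku, we split all quantities into four sectors and treat the constant fermions of the doubly periodic sector separately. We show that this decomposition survives a renormalization group flow, which is the same in all sectors and can be stopped well below the size of the torus.
\end{abstract}

\maketitle

\section{Introduction}

The solution of the two-dimensional Ising model by Onsager and Kaufman expresses the partition function on a torus as a combination of four explicit products. In 1969, Ferdinand and Fisher \cite{FF} determined the asymptotics of these products near the critical point. They found that once the exponential bulk factor is removed, there remains a finite limit, which depends on the shape of the torus through Jacobi theta constants.

The meaning of this limit was understood in the 1980s. Privman and Fisher \cite{PF} proposed that such finite-size terms are \emph{universal}: they do not change when the microscopic interaction is modified. Bl\"ote, Cardy and Nightingale \cite{BCN} and Affleck \cite{Aff} identified their growth on long tori with the central charge of a conformal field theory (CFT). Cardy \cite{Cardy} argued that the full dependence on the shape encodes all the scaling dimensions of the theory, and that these dimensions can be read from the eigenvalues of the transfer matrix. These predictions are now a standard way to identify a universality class numerically.

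For exactly solvable models, much of this picture has been proved. Kenyon, Sun and Wilson \cite{KSW} computed the finite-size terms for wide classes of planar dimer models. Izyurov, Kemppainen and Tuisku \cite{IKT} found the scaling limits of all energy correlations of the nearest-neighbor Ising model on a torus, and Bayraktaroglu and Izyurov \cite{BI} did the same for spins, confirming the formulae of \cite{DSZ}.

No exact solution is known once, say, both diagonals of each square carry a coupling. Pinson and Spencer (see \cite{Spe}) observed that weak perturbations of this kind can be treated by the fermionic renormalization group. Universality of energy correlations was then proved in the plane by Giuliani, Greenblatt and Mastropietro \cite{GGM}, and in a cylinder by Antinucci, Giuliani and Greenblatt \cite{AGG}. The recent preprint \cite{OAI} treats spin and energy correlations in the plane and in smooth simply connected domains, for square-symmetric perturbations. Less is known about partition functions. Giuliani and Mastropietro \cite{GM} obtained the central charge $\frac12$ from tori whose aspect ratio tends to infinity. Giuliani \cite[Open problem 3]{Giu} asked for the finite-size term of these models at a fixed shape, and suggested that the torus and the cylinder should be accessible by renormalization.

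In the present paper we solve this problem for tori of arbitrary shape. There are two difficulties. The logarithm of the partition function must be computed up to an additive $o(1)$. Moreover, one of the four Gaussian integrals around which one would like to expand vanishes at criticality, so it can be neither normalized nor exponentiated.

For the second difficulty we use the idea of \cite{IKT}. The degeneracy there is confined to the doubly periodic sector, and is due to a two-dimensional space of constant fermions. Once that space is separated, the sector is governed by one number, the derivative of the vanishing Pfaffian in the temperature, which is the square root of a determinant of the Laplacian. In \cite{IKT} this is an exact lattice identity. We show that it remains true asymptotically in the presence of an interaction, with a renormalized mass and a renormalized metric.

For the first difficulty, we integrate out the fluctuations only up to the scale $L^{1-\kappa}$, where $L$ is the size of the torus. Up to that scale, the flow sees neither the torus nor the sector, apart from super-polynomially small errors. At that scale, the remaining interaction is small even when summed over the whole torus, so no further logarithm has to be taken. The single-scale estimates that we use are standard in constructive field theory. We include their proofs, since we need them without any symmetry assumption and with control of the torus corrections.

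Our results are perturbative. We do not address the part of Giuliani's problem that concerns domains with a boundary.

\section{Main results}

\subsection{Setup and notation}

Fix a finite family $\X$ of non-empty subsets of $\Z^2$ of finite even cardinality, containing the two edges $\{0,e_1\}$ and $\{0,e_2\}$. An \emph{interaction} is a vector $u\in\R^{\X}$. The critical nearest-neighbor model is the vector $u_0$ equal to $\beta_c=\frac12\log(1+\sqrt2)$ on the two edges and to zero elsewhere.

We identify $\R^2$ with $\C$. Let $\Lambda^\delta\subset\Z^2$ be generated by $\omega_1^\delta,\omega_2^\delta$, where $\delta\omega^\delta_i\to\omega_i$ as $\delta\to0$ and $\im(\omega_2/\omega_1)>0$. The discrete torus is $T=\Z^2/\Lambda^\delta$, and $|T|$ is its number of vertices. A \emph{sector} is a homomorphism $s$ from the period lattice to $\{\pm1\}$. We write $s=ij$ if its values on the two generators are $(-1)^i$ and $(-1)^j$. For a sector $r$, put
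\[
Z_r(u)=\sum_\sigma\exp\Big(\sum_{x\in T}\sum_{X\in\X}u_X\sigma_{x+X}\Big),\qquad \sigma_X=\prod_{y\in X}\sigma_y,
\]
where the sum is over all $\sigma:\Z^2\to\{\pm1\}$ with $\sigma_{x+\omega}=r(\omega)\sigma_x$ for $\omega\in\Lambda^\delta$. Thus $Z_{00}$ is the usual periodic partition function. We write $\E$ for the corresponding expectation, and $f(u)=\lim|T|^{-1}\log Z_{00}(u)$ for the bulk free energy.

Without lattice symmetries, the natural metric of the model need not be the Euclidean one. Given $M\in SL_2(\R)$, we consider
\[
\Lambda=\Z M\omega_1+\Z M\omega_2,\qquad \T=\C/\Lambda,\qquad \tau=M\omega_2/M\omega_1 .
\]
We denote by $|\T|$ the area, by $\theta_2,\theta_3,\theta_4$ the theta constants at $\tau$, and by $\eta$ the Dedekind function, so that $2\eta^3=\theta_2\theta_3\theta_4$. Put
\begin{equation}\label{eq:Xi0}
\Xi_{00}=0,\qquad\Xi_{01}=|\theta_2/\eta|,\qquad\Xi_{10}=|\theta_4/\eta|,\qquad\Xi_{11}=|\theta_3/\eta| .
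\end{equation}

\subsection{Main results}

Our first result identifies the constant term at criticality.

\begin{thm}\label{thm:critical}
There are a neighborhood $U$ of $u_0$, a real-analytic hypersurface $\Crit\subset U$ through $u_0$, transversal to the nearest-neighbor temperature direction, and a real-analytic family $(M_u)_{u\in\Crit}$ of positive symmetric matrices of determinant one, with the following property. For $u\in\Crit$ and every sector $r$, as $\delta\to0$,
\[
e^{-f(u)|T|}Z_r(u)\longrightarrow\frac12\sum_s\Xi_s-\Xi_r ,
\]
where $\tau$ is computed with $M=M_u$. In particular,
\begin{equation}\label{eq:main}
e^{-f(u)|T|}Z_{00}(u)\longrightarrow\frac{|\theta_2|+|\theta_3|+|\theta_4|}{2|\eta|}.
\end{equation}
If the Hamiltonian is invariant under the rotation by $\pi/2$, then $M_u=\mathrm{Id}$.
\end{thm}

The logarithm of the right-hand side of \eqref{eq:main} grows like $\frac\pi{12}\im\tau$ on long tori. This is the coefficient found in \cite{GM}. The full function determines the spectrum, as we now illustrate.

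Consider the model with coupling $\beta$ on the edges, $\beta'$ on both diagonals of each unit square, and $\beta''$ on its four spins. For small $\beta',\beta''$, there is a unique $\beta$ near $\beta_c$ for which this interaction lies on $\Crit$. The row-to-row transfer matrix on a ring of $L$ sites is real symmetric, if the couplings within a row are shared equally between consecutive factors. Let $|\mathsf t_0|\ge|\mathsf t_1|\ge\dots$ be its eigenvalues.

\begin{cor}\label{cor:spectrum}
At this critical point, for each fixed $j$, as $L\to\infty$,
\[
\log|\mathsf t_j|=fL-\frac{2\pi}{L}\Big(\Delta_j-\frac1{24}\Big)+o(L^{-1}),
\]
where $\Delta_0\le\Delta_1\le\dots$ are the scaling dimensions $0,\frac18,1,\frac98,\frac98,2,\dots$ of the Ising CFT:
\[
\sum_jq^{\Delta_j}=\frac12\prod_{l\ge1}(1+q^{l-\frac12})^2+\frac12\prod_{l\ge1}(1-q^{l-\frac12})^2+q^{\frac18}\prod_{l\ge1}(1+q^l)^2 .
\]
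\end{cor}

Our second result covers the critical window. For $m\in\R$, define
\begin{equation}\label{eq:Xi}
\Xi_s(m;\Lambda)=\pm\exp\Big(-\frac{|\T|}{8\pi}\int_0^\infty e^{-m^2t}\sum_{\omega\in\Lambda\setminus0}s(\omega)e^{-|\omega|^2/4t}\,\frac{dt}{t^2}\Big).
\end{equation}
The sign is that of $m$ if $s=00$, and is $+$ otherwise. At $m=0$ these functions reduce to \eqref{eq:Xi0}, see Section \ref{sec:gauss}.

\begin{thm}\label{thm:window}
There is a real-analytic function $\mu$ on $U$, with zero set $\Crit$ and non-zero gradient there, such that if $u^\delta\to u\in\Crit$ and $\mu(u^\delta)/\delta\to m\in\R$, then
\[
e^{-f(u^\delta)|T|}Z_r(u^\delta)\longrightarrow\frac12\sum_s\Xi_s(m;\Lambda)-\Xi_r(m;\Lambda).
\]
\end{thm}

The limit is the scaling function of \cite{FF}, that is, the partition function of a massive Majorana fermion \cite{SI}. It depends on the interaction only through $M_u$ and $\mu$. This is the hypothesis of Privman and Fisher at zero magnetic field.

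We also compute the correlations. For $s\ne00$, let $S_s$ be the meromorphic function with $S_s(z+\omega)=s(\omega)S_s(z)$ for $\omega\in\Lambda$, with simple poles on $\Lambda$ only, and with residue $1$ at the origin. Let $\zeta$ be the Weierstrass function of $\Lambda$. Diagonal entries of the matrices below are zero. Put
\[
\mathcal E(z_1,\dots,z_n)=\sum_{s\ne00}\frac{\Xi_s}{\Xi_{01}+\Xi_{10}+\Xi_{11}}\,\big|\Pf[S_s(z_i-z_j)]\big|^2
\]
for even $n$, and for odd $n$ put
\[
\mathcal E(z_1,\dots,z_n)=\frac{\pi(\im\tau)^{\frac12}|\theta_2\theta_3\theta_4|}{|\T|^{\frac12}(|\theta_2|+|\theta_3|+|\theta_4|)}
\left|\Pf\begin{bmatrix}\zeta(z_i-z_j)&\mathbf 1\\-\mathbf 1^{\top}&0\end{bmatrix}\right|^2 .
\]

\begin{thm}\label{thm:corr}
There are real-analytic functions $e_X,c_X$ on $\Crit$, $X\in\X$, such that the following holds. If $u\in\Crit$, $X_1,\dots,X_n\in\X$, and the points $\delta M_ux_i$, where $x_i=x_i^\delta\in\Z^2$, converge to distinct points $z_i\in\T$, then
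\[
\delta^{-n}\,\E\prod_{i=1}^n\big(\sigma_{x_i+X_i}-e_{X_i}\big)\longrightarrow c_{X_1}\cdots c_{X_n}\,\mathcal E(z_1,\dots,z_n).
\]
If $X$ is an edge, then $c_X(u_0)=1/\pi$, so $c_X\neq0$ near $u_0$.
\end{thm}

For $u=u_0$ and edges $X_i$, these are the limits computed in \cite{IKT}.

\section{Partition functions and Grassmann integrals}\label{sec:grassmann}

We first write the four sectors as Grassmann integrals, in the manner of Samuel \cite{Sam} and, for the interaction, of \cite{Spe,GGM}. Given a sector $s$, take anticommuting variables $\phi_1(x),\dots,\phi_4(x)$ with $\phi_a(x+\omega)=s(\omega)\phi_a(x)$. Let $\int_s$ be the Berezin integral that gives the value $1$ to $\prod_{x\in T}\phi_1\phi_2\phi_3\phi_4(x)$. Put
\[
S=\sum_{x\in T}\sum_{a<a'}\phi_a(x)\phi_{a'}(x),\qquad
y_b=\begin{cases}\phi_1(x)\phi_3(x+e_1),&b=\{x,x+e_1\},\\ \phi_2(x)\phi_4(x+e_2),&b=\{x,x+e_2\}.\end{cases}
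\]
A set $\xi$ of edges of $T$ is \emph{even} if all its degrees are even. It then has a homology class $[\xi]\in\Lambda^\delta/2\Lambda^\delta$.

\begin{lem}\label{lem:signs}
The integral $\int_se^S\prod_{b\in\xi}y_b$ vanishes unless $\xi$ is even. For even $\xi$, it equals $1$ if $[\xi]=0$, and $-s([\xi])$ otherwise.
\end{lem}

\begin{proof}
Multiply the claimed values by $\prod_{b\in\xi}t_b$ and sum over $\xi$. By Cimasoni's theorem \cite{Cim} (see also \cite[Section 3]{IKT}), the square of this sum is the Kac--Ward determinant $\det(\mathrm{Id}-\mathsf W)$ in the sector $s$. Here $\mathsf W$ is indexed by oriented edges. Its entry is $t_be^{\ii\vartheta/2}$ when the second edge continues $b$ with a turn $\vartheta\in\{0,\pm\frac\pi2\}$, and zero otherwise.

The generating function of the integrals is $\Pf(\mathsf A+\mathsf B)$, where $\mathsf A$ and $\mathsf B$ are the matrices of $S$ and of $\sum t_by_b$. Identify $\phi_a(x)$ with the edge leaving $x$ in the direction $\ii^{a-1}$. Each block of $\mathsf A$ has entries $\sgn(a'-a)$, Pfaffian $1$, and inverse $(-1)^{a+a'}\sgn(a'-a)$. Hence the entry of $-\mathsf B\mathsf A^{-1}$ between an edge $b$ of direction $a$ and a continuation of direction $a'$ is $(-1)^{a+a'}t_b$, with an extra minus sign if $\{a,a'\}=\{1,4\}$. The diagonal matrix with entries $(-e^{\ii\pi/4})^a$ conjugates this matrix to $\mathsf W$. So the two polynomials have the same square, and both have constant term $1$.
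\end{proof}

Write $\varepsilon_b=\sigma_x\sigma_{x'}$ for $b=\{x,x'\}$. The sum of $\prod_{b\in\xi}\varepsilon_b$ over the configurations that enter $Z_r$ is $2^{|T|}r([\xi])$ for even $\xi$, and zero otherwise. By Lemma \ref{lem:signs}, it follows that for every multilinear polynomial $F$ in the edge variables,
\begin{equation}\label{eq:transfer}
\sum_\sigma F(\varepsilon)=2^{|T|}\Big(\frac12\sum_s\int_s-\int_r\Big)e^SF(y).
\end{equation}

For later use, we allow the couplings $u_X(x)$ to be complex and to depend on $x$. Put $t_c=\tanh\beta_c=\sqrt2-1$.

\begin{lem}\label{lem:rep}
If $\epsilon=\max_x|u(x)-u_0|$ is small enough, then
\begin{equation}\label{eq:sectors}
Z_r=\frac12\sum_sI_s-I_r,\qquad I_s=e^{g_0|T|}\int_s\exp\Big(S+t_c\sum_by_b+\sum_Y\Phi_Y\Big),
\end{equation}
where $e^{g_0}=2\cosh^2\beta_c$ and $Y$ runs over the non-empty subsets of $T$ that are connected by steps of bounded length. Each $\Phi_Y$ is a multilinear polynomial in the $y_b$ within a bounded distance of $Y$. Its coefficients are holomorphic functions of $(u(x))_{x\in Y}$, bounded by $(C\epsilon)^{|Y|}$. If $|Y|\le c/\delta$, then $\Phi_Y$ is given by a translation covariant formula that does not depend on the torus.
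\end{lem}

\begin{proof}
Write each $\sigma_X$ as a product of edge variables, by joining the points of $X$ in pairs. The Boltzmann weight becomes
\[
w(\varepsilon)=(\cosh\beta_c)^{2|T|}\prod_b(1+t_c\varepsilon_b)\,e^{\sum_xU_x(\varepsilon)},
\]
where $U_x$ has bounded range and $|U_x|\le C\epsilon$. Regard $w$ as a function of \emph{unconstrained} signs $\varepsilon_b$. Its multilinear extension $F(y)$ is the average over $\varepsilon$ of $w(\varepsilon)\prod_b(1+\varepsilon_by_b)$. Thus
\[
F(y)=(\cosh\beta_c)^{2|T|}\prod_b(1+t_cy_b)\cdot\mathbf P_y\big[e^{\sum_xU_x}\big],
\]
where $\mathbf P_y$ is the product of the normalized complex weights
\[
\frac{(1+t_c\varepsilon_b)(1+y_b\varepsilon_b)}{2(1+t_cy_b)} .
\]
Call two sites adjacent if the corresponding $U_x$ share a variable. Expanding $\prod_x(1+(e^{U_x}-1))$ gives a gas of connected polymers $Y$ with activities $\mathbf P_y[\prod_{x\in Y}(e^{U_x}-1)]$. For complex $|y_b|\le1$, these are bounded by $(C\epsilon)^{|Y|}$. By the cluster expansion \cite{KP}, the logarithm of the partition function of this gas is $\sum_Y\Phi_Y$, where $\Phi_Y$ collects the clusters with union $Y$ and obeys the same bound with a larger $C$. Substituting the nilpotent elements $y_b$ retains the multilinear Taylor coefficients, which are bounded by Cauchy's inequality. Now apply \eqref{eq:transfer}.
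\end{proof}

Two of the four components are massive and can be decoupled, as in \cite{Ple}. The \emph{symbol} of a translation invariant matrix is $K(k)=\sum_xK(0,x)e^{\ii k\cdot x}$, $k\in[-\pi,\pi]^2$. We write $Q_K(\psi)=\frac12\sum\psi(x)\cdot K(x,x')\psi(x')$. Let $p_i=1+t_ce^{\ii k_i}$, and substitute
\begin{equation}\label{eq:shift}
(\phi_1,\phi_2)=\psi,\qquad(\phi_3,\phi_4)=B\psi+\tilde\psi,\qquad B(k)=\begin{pmatrix}-1&-\bar p_2\\ \bar p_1&1\end{pmatrix}.
\end{equation}
Computing the Schur complement gives $S+t_c\sum y_b=Q_{K_0}(\psi)+\sum_x\tilde\psi_1(x)\tilde\psi_2(x)$, with
\begin{equation}\label{eq:K0}
K_0=\begin{pmatrix}\bar p_1-p_1&2-p_1\bar p_2\\ p_2\bar p_1-2&p_2-\bar p_2\end{pmatrix},\qquad\det K_0=4t_c^2(2-\cos k_1-\cos k_2).
\end{equation}
The last identity is the relation between the Kac--Ward determinant and the Laplacian used in \cite{IKT}. Note that $K_0(0)=0$. Note also that
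\begin{equation}\label{eq:yconst}
y_b=-\sqrt2\,\psi_1\psi_2\qquad\text{if $\psi$ is constant and }\tilde\psi=0 .
\end{equation}

\section{The Gaussian sectors and the constant fermions}\label{sec:gauss}

The interaction will replace $K_0$ by a nearby symbol. Let $\mathcal K$ be the finite-dimensional space of $2\times2$ symbols with frequencies in $\{-1,0,1\}^2$ and with $K(-k)=-K(k)^\top$. Fix a norm on it. We call $m(K)=K_{12}(0)$ the \emph{mass} of $K$, and we call $K$ \emph{real} if its Fourier coefficients are real.

The function $\det K(k)-m(K)^2$ is even and vanishes at the origin. It therefore equals $\det K_0(k)+O(\|K-K_0\||k|^2)$. Also $\|K(k)\|\le C(|m(K)|+|k|)$. Hence there is $c_0>0$ such that, whenever $\|K-K_0\|\le c_0$,
\begin{equation}\label{eq:inverse}
\|K(k)^{-1}\|\le\frac C{|m(K)|+|k|}\qquad\text{if $K$ is real or }|m(K)|\le c_0|k| .
\end{equation}
For the rest of this section, $K$ is real and $\|K-K_0\|\le c_0$. Define $a=a(K)>0$, a positive symmetric matrix $M=M(K)$ of determinant one, and $f_0(K)$ by
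\[
\det K(k)=m(K)^2+a^2|M^{-1}k|^2+O(|k|^4),\qquad f_0(K)=\frac12\int\log\det K(k)\,\frac{d^2k}{(2\pi)^2}.
\]

The momenta of the sector $s$ are the $k$ modulo $2\pi\Z^2$ with $e^{\ii k\cdot\omega}=s(\omega)$ on $\Lambda^\delta$. The Berezin integral of $e^{Q_K}$ in this sector is
\[
\Pf_sK=\prod_{k\equiv-k}K_{12}(k)\prod_{\{k,-k\}:\,k\not\equiv-k}\det K(k).
\]
For small $c_0$, all factors with $k\ne0$ are positive. The momentum $k=0$ occurs only for $s=00$, and we write $\Pf_{00}K=m(K)\Pf^\star K$.

\begin{lem}\label{lem:det}
Uniformly in $K$, as $\delta\to0$,
\[
\Pf_sK=e^{f_0(K)|T|}\;\Xi_s\Big(\frac{m(K)}{a\delta};\,\delta M\Lambda^\delta\Big)\,(1+O(\delta)).
\]
\end{lem}

For $m(K)=0$, this is a variant of \cite[Theorem 1]{KSW}.

\begin{proof}
Both sides vanish if $s=00$ and $m(K)=0$, so we exclude this case. Let $q(k)=m(K)^2+a^2|M^{-1}k|^2$, and put
\[
G(k)=\sum_{l\in\Z^2}\int_1^\infty e^{-tq(k+2\pi l)}\frac{dt}t,\qquad g=\log\det K+G .
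\]
The function $\log v+\int_1^\infty e^{-tv}dt/t$ is entire in $v$. So, near the origin, $g$ is the sum of a smooth function and of $\log(\det K/q)$. The third derivatives of the latter are $O(|k|^{-1})$, uniformly in $K$, and thus integrable. Hence the Fourier coefficients of $g$ are $O(|x|^{-3})$. By Poisson summation, the sum of $g$ over the momenta of the sector is $|T|$ times its mean, up to $O(\delta)$. For $G$, Poisson summation shows that the sum exceeds $|T|$ times the mean by
\[
\int_1^\infty\frac{|T|}{4\pi a^2t}\,e^{-m(K)^2t}\sum_{\omega\in\Lambda^\delta\setminus0}s(\omega)e^{-|M\omega|^2/4a^2t}\,\frac{dt}t .
\]
Extending the integral to $(0,1)$ costs an exponentially small error. Replacing $a^2\delta^2t$ by $t$ gives $-2\log|\Xi_s|$.
\end{proof}

By Poisson summation and the Mellin transform, $\Xi_s(m;\Lambda)^2$ is the $\zeta$-regularized determinant of $-\Delta+m^2$ in the sector $s$, up to a factor $\exp(O(m^2\log|m|))$ as $m\to0$. Kronecker's limit formula, in the four forms recorded in \cite[Section 4]{IKT}, therefore gives $\Xi_s(0;\Lambda)=\Xi_s$ and
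\begin{equation}\label{eq:kronecker}
\lim_{m\to0}m^{-1}\Xi_{00}(m;\Lambda)=(|\T|\im\tau)^{\frac12}|\eta|^2 .
\end{equation}
It is clear from \eqref{eq:Xi} that $\Xi_s$ and $\Xi_{00}/m$ are continuous in $(m,\Lambda)$, and that $|\Xi_s|\to1$ as $|m|\to\infty$. Dividing Lemma \ref{lem:det} by the mass, and using continuity when the mass vanishes, we obtain
\begin{equation}\label{eq:pfbounds}
|\Pf_sK|\le Ce^{f_0(K)|T|},\qquad\Pf^\star K\le C\delta^{-1}e^{f_0(K)|T|}.
\end{equation}

We now introduce a cutoff. Let $\chi(k)\in[0,1]$ be even and equal to $1$ near the origin. Let $\mathbf E$ be the Gaussian Grassmann expectation whose covariance has symbol $-\chi K^{-1}$ at the \emph{non-zero} momenta of the sector, and zero at $k=0$. Define
\begin{equation}\label{eq:bracket}
\langle F\rangle_{K,\chi}=
\begin{cases}\Pf_sK\cdot\mathbf EF,&s\ne00,\\[2pt]
\Pf^\star K\cdot\Big(m(K)\,\mathbf EF+|T|^{-1}[\psi^0_1\psi^0_2]\,\mathbf EF(\psi+\psi^0)\Big),&s=00.\end{cases}
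\end{equation}
Here $\psi^0$ is a constant fermion, and $[\psi^0_1\psi^0_2]$ extracts a coefficient. If $m(K)\ne0$, both lines are $\Pf_sK$ times the expectation with the full covariance $-\chi K^{-1}$. So \eqref{eq:bracket} is the continuous extension of that product to zero mass. For $\chi\equiv1$, it is the Berezin integral of $e^{Q_K}F$.

\section{Effective interactions in the plane and on a torus}

The three lemmas below adapt standard tools: the combination of a tree formula with Gram's inequality \cite{GK,Les}, and the bookkeeping of derivatives of \cite{GMR}. Distances are measured in the maximum norm.

\subsection{Integration of one scale}

Fix an integer scale $\ell\ge1$. A \emph{letter} at $x$ is one of the symbols
\[
\ell^{\frac12+|\nu|}\nabla^\nu\psi_i(x),\qquad i=1,2,\quad|\nu|\le2,
\]
where $\nabla$ is the forward difference. At $\ell=1$ we also admit the letters $\tilde\psi_i(x)$. A \emph{term} consists of a coefficient $v$, a word $P$ of even length $|P|\ge0$, and a site called its \emph{anchor}. Its \emph{radius} $\rho$ is the largest distance from the anchor to one of its letters. An \emph{expression} is a formal sum of terms, on $\Z^2$ or on $T$.

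An expression on $T$ defines an element of the Grassmann algebra in each sector. A $\Lambda^\delta$-periodic expression $V$ on $\Z^2$ has a projection $V^T$, the sum of its terms anchored in a fundamental domain. Coefficients may lie in any commutative Banach algebra.

Put $w(\rho)=w_\ell(\rho)=\exp\sqrt{\rho/\ell}$, so that $w(\rho+\rho')\le w(\rho)w(\rho')$. Given $\gamma\ge1$, let $h=8\gamma$ and
\[
\|V\|_\ell=\sup_\square\sum|v|\,h^{|P|}w(\rho)^3,\qquad|V|_\ell=\sup_\square\sum|v|\,(h/2)^{|P|}w(\rho).
\]
The sums are over the terms anchored in an $\ell\times\ell$ square $\square$.

An antisymmetric covariance $\Gamma$ on the letters has \emph{Gram constant} $\gamma$ if its entries are scalar products between two families of vectors of norm at most $\gamma$. We write $\Gamma*$ for the Gaussian convolution. We let $\Cum_p^\Gamma(V_1,\dots,V_p)$ be the corresponding joint cumulant divided by $p!$, so that
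\[
\Gamma*e^V=\exp\sum_{p\ge1}\Cum^\Gamma_p(V,\dots,V)
\]
on a torus, whenever the series converges absolutely. Each term of the cumulant inherits the anchor of its first argument.

\begin{lem}\label{lem:tree}
Suppose that $\Gamma$ has Gram constant $\gamma$, and that $|\Gamma|\le Aw(d)^{-2}$ for letters at distance $d$, where $A\ge1$. Then, with an absolute constant $C$,
\[
|\Cum_p^\Gamma(V_1,\dots,V_p)|_\ell\le(CA)^{p-1}\prod_i\|V_i\|_\ell .
\]
If all anchors of $V_1$ are at distance at least $d$ from all anchors of $V_2$, the bound gains a factor $w(d)^{-1}$.
\end{lem}

\begin{proof}
We use the forest formula \cite{BK,AR}. It writes the joint cumulant of words $P_1,\dots,P_p$ as a sum over the trees on $\{1,\dots,p\}$. Each edge $ij$ of the tree contracts a letter of $P_i$ with a letter of $P_j$, and gives an entry of $\Gamma$. The remaining letters are convolved with the covariance $\mathsf s_{ij}\Gamma$. Here $(\mathsf s_{ij})$ is a positive semi-definite matrix with unit diagonal, which is averaged over a probability measure depending only on the tree. This covariance still has Gram constant $\gamma$. So the Pfaffian produced by contracting $2l$ letters is at most $\gamma^{2l}$, and a fortiori at most $(2\gamma)^{2l}$.

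Suppose that $i$ has degree $d_i$ in the tree. We choose its $d_i$ tree letters, and decide for each other letter whether it is contracted or kept. This gives a factor of at most
\[
d_i!\binom{|P_i|}{d_i}(h/2+2\gamma)^{|P_i|-d_i}\le d_i!\,h^{|P_i|}.
\]
Root the tree at $1$. For $j\neq1$, let $x_j$ be the anchor of $P_j$, and let $x'_j$ be the position of the letter of its parent to which it is attached. The corresponding entry of $\Gamma$ is at most $Aw(\rho_j)^2w(|x_j-x_j'|)^{-2}$. Define the \emph{size} of the configuration to be $\sum_i\rho_i+\sum_{j\ne1}|x_j-x_j'|$. All letters and anchors lie within this distance of the first anchor.

Multiply the contribution of the configuration by $w(\text{size})$. Each $j\ne1$ is then left with the weight $Aw(\rho_j)^3w(|x_j-x'_j|)^{-1}$. Summing over the terms from the leaves to the root, each $j\ne1$ contributes at most $CA\,d_j!\,\|V_j\|_\ell$, and the root at most $d_1!\,\|V_1\|_\ell$. Finally, there are $(p-2)!/\prod(d_i-1)!$ trees with given degrees. So the sum of $\prod d_i!$ over all trees is at most $p!\,C^{p-1}$. Both claims follow.
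\end{proof}

Let $L\asymp\delta^{-1}$ be the length of the shortest non-zero vector of $\Lambda^\delta$. The periodization of a planar covariance in the sector $s$ is $\Gamma^s(x,x')=\sum_\omega s(\omega)\Gamma(x,x'+\omega)$.

\begin{lem}\label{lem:period}
Let $\ell\le L$, and let $\Gamma$ be translation invariant with $|\Gamma|\le Aw(d)^{-3}$. Suppose that $\Gamma$ and $\Gamma^s$ have Gram constant $\gamma$. Then $|\Gamma^s|\le CAw(d)^{-2}$ on $T$, and for $\Lambda^\delta$-periodic expressions $V_i$,
\[
\big|\Cum_p^{\Gamma^s}(V_1^T,\dots,V_p^T)-\Cum_p^\Gamma(V_1,\dots,V_p)^T\big|_\ell\le\frac{(CA)^p}{w(L/4)}\prod_i\|V_i\|_\ell .
\]
\end{lem}

\begin{proof}
The first claim holds because $\sum_\omega w(|x+\omega|)^{-1}\le C$. For the second, write each tree edge in the forest formula on $T$ as a sum over $\omega$. These sums lift the tree to the plane, and the signs $s(\omega)$ are absorbed by the quasi-periodicity of the letters. We obtain the projection of the planar forest formula, except that the Pfaffians contain $\Gamma^s$ instead of $\Gamma$.

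By the previous proof, the configurations of size greater than $L/4$ satisfy the required bound in each of the two formulae. In the other configurations, all letters are within $L/2$ of each other, so $|\Gamma^s-\Gamma|\le CAw(L/2)^{-1}$. Convex combinations of $\Gamma$ and $\Gamma^s$ have Gram constant $\gamma$. Differentiating along the segment between them, we see that a Pfaffian of order $2l$ changes by at most $CAw(L/2)^{-1}(2\gamma)^{2l}$. The previous proof now applies again.
\end{proof}

The next lemma passes from the scale $\ell$ to the scale $R\ell$. It uses the fact that $\psi$ has only two components.

\begin{lem}\label{lem:loc}
There is a constant $C_1$ such that the following holds for all integers $R\ge36$ and all expressions in $\psi$. The decompositions are linear, and they are identities in the Grassmann algebra of every torus and sector.
\begin{enumerate}
\item A translation invariant $V$ can be written as $e|T|+Q_D+V'$, where $Q_D$ is a combination of the sums $\sum_x\psi_1\psi_2(x)$ and $\sum_x\psi_i\nabla_l\psi_j(x)$, and
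\[
\ell^2|e|+\ell|m(D)|+\|D\|+\|Q_D\|_\ell\le C_1|V|_\ell,\qquad\|V'\|_{R\ell}\le C_1R^{-1}|V|_\ell .
\]
\item An expression $O$ anchored at the origin can be written as $o+\lambda\psi_1\psi_2(0)+O'$, where
\[
|o|+\ell^{-1}|\lambda|\le C_1|O|_\ell,\qquad\|O'\|_{R\ell}\le C_1R^{-2}|O|_\ell .
\]
\item Every expression satisfies $\|V\|_{R\ell}\le R^2|V|_\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
The \emph{dimension} of a word is the sum of $\frac12+|\nu|$ over its letters. Rewriting a term in the letters of scale $R\ell$ multiplies its coefficient by $R^{-\dim}$. A square of side $R\ell$ consists of $R^2$ squares of side $\ell$, and $w_{R\ell}^3\le w_\ell^{1/2}$. This gives (3).

In words of length $2$ and $4$, expand each letter with $|\nu|\le1$ around the anchor $x$. Summing along monotone lattice paths, we get that $\psi(x')-\psi(x)-(x'-x)\cdot\nabla\psi(x)$ is a signed sum of at most $4\rho^2$ second differences. Likewise, $\nabla_l\psi(x')-\nabla_l\psi(x)$ is a signed sum of at most $2\rho$ of them. The radius does not grow. The sum of the absolute values of the coefficients grows by a factor of at most $(1+2\rho/\ell)^8\le Cw_\ell(\rho)^{1/2}$.

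After this expansion, every word of dimension less than $3$ has all its letters at the anchor. It is empty, or of type $\psi\psi$, $\psi\nabla\psi$ or $\psi\psi\psi\psi$. The last type vanishes by anticommutativity, and the other three form $e|T|+Q_D$. All remaining words satisfy $R^22^{|P|}R^{-\dim}\le64R^{-1}$, which proves (1). For (2), we extract only the dimensions $0$ and $1$, and the factor $R^2$ is absent.
\end{proof}

\subsection{The flow in the plane}

Fix a radial function $0\le\chi\le1$ of Gevrey class $\frac32$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. Put $\ell_j=R^j$, $\chi_0\equiv1$, and $\chi_j(k)=\chi(\ell_jk)$ for $j\ge1$. We define a sequence $(g_j,K_j,D_j,W_j)$, where $K_j,D_j\in\mathcal K$ and $W_j$ is a translation invariant planar expression at scale $\ell_j$. As in \cite{GGM}, the local quadratic terms are moved into the covariance at each step.

Start with $g_0,K_0$ from Section \ref{sec:grassmann}, and with $D_0=0$. Let $W_0$ be the planar sum $\sum_Y\Phi_Y$ after the substitution \eqref{eq:shift}, where $\Phi_Y$ is anchored at the lexicographically first point of $Y$. The number of sets $Y$ with a given anchor and cardinality, the number of words in $\Phi_Y$, and their weights are all at most $C^{|Y|}$. So Lemma \ref{lem:rep} gives $\|W_0\|_1\le C|u-u_0|$. Step $j$ is defined by
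\begin{equation}\label{eq:step}
\begin{gathered}
K_{j+1}=K_j+D_j,\qquad\Gamma_j=-(\chi_j-\chi_{j+1})(K_j+\chi_jD_j)^{-1},\\
\sum_{p\ge1}\Cum_p^{\Gamma_j}(W_j,\dots,W_j)=e_{j+1}|T|+Q_{D_{j+1}}+W_{j+1},\\
g_{j+1}=g_j+e_{j+1}+\frac12\int\log\frac{\det(K_j+\chi_jD_j)}{\det K_{j+1}}\,\frac{d^2k}{(2\pi)^2}.
\end{gathered}
\end{equation}
The second line is the decomposition of Lemma \ref{lem:loc}(1). In step $0$, we add to $\Gamma_0$ the covariance of the weight $\exp\sum_x\tilde\psi_1\tilde\psi_2(x)$, and set $\tilde\psi=0$ after the convolution.

Write $m_j=m(K_j)$. We call step $j$ \emph{allowed} if $u$ is real, or if $|m_j|,|m_{j+1}|\le c_0/\ell_{j+1}$.

\begin{prop}\label{prop:flow}
One can choose $\gamma$ and $R$ so that the following holds for complex $u$ close to $u_0$. As long as the preceding steps are allowed, the flow is well defined and
\begin{equation}\label{eq:flow}
\|W_j\|_{\ell_j}+\|Q_{D_j}\|_{\ell_j}+\|D_j\|+\ell_j|m(D_j)|+\ell_j^2|e_j|\le C|u-u_0|\,\ell_j^{-1/2}.
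\end{equation}
The flow is real for real $u$. It is holomorphic in $u$ on open sets where the steps are allowed.
\end{prop}

\begin{proof}
Assume \eqref{eq:flow} up to $j$. Then all symbols on the segment from $K_j$ to $K_{j+1}$ are within $c_0$ of $K_0$. The symbol $\Gamma_j$ is supported in $\ell_{j+1}^{-1}\le|k|\le C\ell_j^{-1}$. By \eqref{eq:inverse}, it is bounded there by $C/|k|$, with $C$ independent of $R$. Each factor $\ell_j\nabla$ has a bounded symbol on this support. The Fourier representation of the covariance of two letters is thus a scalar product of vectors whose squared norms are at most
\[
C\ell_j\int_{|k|\le C/\ell_j}\frac{d^2k}{|k|}.
\]
This is a constant independent of $j$ and $R$. We fix $\gamma\ge1$ so that $\gamma^2$ exceeds twice this constant, and so that $\gamma$ is also a Gram constant for $\tilde\psi$. On a torus with $\delta\ell_j\to0$, the integral is replaced by a Riemann sum over non-zero momenta. So the same $\gamma$ works there for small $\delta$. This fixes $h$ and $C_1$, and we take an integer $R\ge\max(36,16C_1^2)$.

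As a function of $\ell_jk$, the matrix $(K_j+\chi_jD_j)/(|m_j|+\ell_j^{-1})$ satisfies uniform Gevrey bounds on the support of $\Gamma_j$, and is uniformly invertible there. Its inverse then satisfies uniform Gevrey bounds too. Hence the covariance of two letters at distance $d$ is at most
\[
C\exp(-c(d/\ell_j)^{2/3})\le Aw_{\ell_j}(d)^{-3},
\]
with $A$ depending on $R$ but not on $j$.

If $|u-u_0|$ is small in terms of $A$, then Lemma \ref{lem:tree} bounds the norm $|\cdot|_{\ell_j}$ of the series in \eqref{eq:step} by $2\|W_j\|_{\ell_j}$. Lemma \ref{lem:loc} gives $\|W_{j+1}\|_{\ell_{j+1}}\le\frac12R^{-1/2}\|W_j\|_{\ell_j}$, together with the other bounds. All series converge uniformly, which gives holomorphy.
\end{proof}

\subsection{The flow on a torus}

To include correlations, we add $\alpha_i$ to the coupling $u_{X_i}(x_i)$, $i=1,\dots,n$, and work modulo $\alpha_1^2,\dots,\alpha_n^2$. The terms of $\sum\Phi_Y$ that contain $\alpha_i$ and no other source form an expression $\alpha_iO_{i,0}$, which we anchor at $x_i$. In the plane, define
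\begin{equation}\label{eq:obs}
O_{i,j+1}=\sum_{p\ge1}p\,\Cum_p^{\Gamma_j}(O_{i,j},W_j,\dots,W_j),
\end{equation}
rewritten by Lemma \ref{lem:loc}(2). We say that a quantity is \emph{negligible} if it is $O(\delta^l)$ for every $l$.

\begin{prop}\label{prop:torus}
Fix $0<\kappa<1$, and let $N$ be the largest integer with $\ell_N\le\delta^{-1+\kappa}$. Let $u$ be real and close to $u_0$. If $n>0$, assume that the norms $\|O_{i,j}\|_{\ell_j}$ are bounded and that the $x_i$ are at mutual distances at least $c/\delta$ on $T$. Then, in each of the four sectors,
\[
I_s=e^{g_N|T|}\Big\langle\exp\Big(Q_{D_N}+W_N^T+\sum_i\alpha_iO_{i,N}+H_N\Big)\Big\rangle_{K_N,\chi_N},
\]
where $\|H_N\|_{\ell_N}$ is negligible. For $n=0$, this is uniform in $u$.
\end{prop}

\begin{proof}
We prove the identity for all $j\le N$ by induction. For $j=0$, with $\tilde\psi$ still to be integrated, it is Lemma \ref{lem:rep}. The error $H_0$ collects the planar and toric sets with $|Y|>c/\delta$, which include all sets containing two sources. It is exponentially small.

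Multiplying a Gaussian weight by $e^{Q_{D_j}}$ changes the covariance $-\chi_jK_j^{-1}$ into
\[
-\chi_j(K_j+\chi_jD_j)^{-1}=\Gamma_j-\chi_{j+1}K_{j+1}^{-1}.
\]
Therefore, for every $F$,
\[
\langle e^{Q_{D_j}}F\rangle_{K_j,\chi_j}=\prod_{k\ne0}\Big(\frac{\det(K_j+\chi_jD_j)}{\det K_{j+1}}\Big)^{\frac12}\,\langle\Gamma_j^s*F\rangle_{K_{j+1},\chi_{j+1}} .
\]
This holds for non-zero masses, and hence for all masses by the continuity of \eqref{eq:bracket}. The logarithm of the ratio of determinants vanishes for $|k|\le\ell_j^{-1}$, and its derivatives of order $l$ are $O(\ell_j^l)$. Since $\delta\ell_j\le\delta^\kappa$, Poisson summation replaces its sum by $|T|$ times its mean, with a negligible error.

Now take $F=e^V$, with $V=W_j^T+\sum\alpha_iO_{i,j}+H_j$. We give the $\alpha_i$ a small fixed norm, so that the cumulant series converges by Lemma \ref{lem:tree}, and we expand it multilinearly. The terms containing $H_j$ are $O(\|H_j\|_{\ell_j})$. Those containing two sources are negligible by the last claim of Lemma \ref{lem:tree}, since $w_{\ell_j}(c/\delta)\ge\exp(c'\delta^{-\kappa/2})$. By Lemma \ref{lem:period}, the other terms are the projections of \eqref{eq:step} and \eqref{eq:obs}, up to a negligible error.

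Lemma \ref{lem:loc}(3) now gives $\|H_{j+1}\|_{\ell_{j+1}}\le C\|H_j\|_{\ell_j}$ plus a uniformly negligible term. Since $N=O(\log\delta^{-1})$, the claim follows.
\end{proof}

\section{The critical surface and the renormalized observables}

Write $u=u'+\beta v$. Here $v$ equals $1$ on the two edges and $0$ elsewhere, and $u'$ lies in a fixed affine hyperplane through $u_0$ transversal to $v$.

\begin{lem}\label{lem:surface}
There is a holomorphic function $\beta_*(u')$ near $u_0$, with $\beta_*(u_0)=0$, such that all steps are allowed at $u'+\beta_*v$. At that point,
\[
m_j=O(\ell_j^{-3/2}),\qquad K_j\to K_*(u'),\qquad\partial_\beta m_j\to\dot m_*(u')\ne0 .
\]
The limits are holomorphic in $u'$, and all these quantities are real for real $u'$. Moreover, if $j\to\infty$ and $\ell_j|\beta-\beta_*|\to0$, then, uniformly in $u'$,
\begin{equation}\label{eq:near}
K_j=K_*+o(1),\qquad m_j=(\dot m_*+o(1))(\beta-\beta_*)+O(\ell_j^{-3/2}).
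\end{equation}
\end{lem}

\begin{proof}
At $u_0$, all $W_j$ and $D_j$ vanish, and $\partial_\beta W_0$ equals $(1-t_c^2)\sum_by_b$ plus a constant. In the linearized flow, a quadratic word containing a derivative never contributes to the mass. By \eqref{eq:yconst}, it follows that
\[
\partial_\beta m_j(u_0)=\dot m:=-2\sqrt2(1-t_c^2)\qquad\text{for all }j\ge2 .
\]

We choose first a large $j_0$, then a small $\varrho$, and then a small complex neighborhood for $u'$. Put $\varrho_j=\varrho R^{j_0-j}$. We construct holomorphic functions $\beta_j(u')$, $j\ge j_0$, with the following properties. The flow is defined up to level $j$ on the disc $|\beta-\beta_j|<\varrho_j$, the mass $m_j$ vanishes at its center, and on this disc
\begin{equation}\label{eq:deriv}
|\partial_\beta m_j-\dot m|\le\tfrac14|\dot m|+C\sum_{j_0\le i<j}\ell_i^{-1/2}\le\tfrac12|\dot m| .
\end{equation}
For $j=j_0$, this is the implicit function theorem. We may also assume that $|u-u_0|\le C\varrho$ on the first disc.

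Suppose that $\beta_j$ is constructed. By \eqref{eq:flow}, on its disc
\[
|m_{j+1}-m_j|\le C\varrho\,\ell_j^{-3/2}\le C\varrho_j\ell_j^{-1/2},
\]
with $C$ independent of $j_0$ and $\varrho$. Also $|m_j|\le2|\dot m|\varrho_j$. So step $j$ is allowed if $\varrho$ is small. By \eqref{eq:deriv}, $|m_j|\ge\frac12|\dot m||\beta-\beta_j|$. For large $j_0$, Rouch\'e's theorem gives a unique zero $\beta_{j+1}$ of $m_{j+1}$ within $\varrho_j/4$ of $\beta_j$, and $|\beta_{j+1}-\beta_j|\le C\varrho_j\ell_j^{-1/2}$. The new disc lies within $\varrho_j/2$ of $\beta_j$. Cauchy's inequality gives $|\partial_\beta(m_{j+1}-m_j)|\le C\ell_j^{-1/2}$ on it, which completes the induction.

Thus $\beta_j$ converges uniformly to some $\beta_*$, with $|\beta_j-\beta_*|\le C\ell_j^{-3/2}$. The first claims follow from the summable bounds above and from \eqref{eq:flow}. The functions $K_j$ and $\partial_\beta m_j$ are bounded and holomorphic on a disc of radius of order $\ell_j^{-1}$ around $\beta_*$. Hence they vary by $O(\ell_j|\beta-\beta_*|)$, which gives \eqref{eq:near}.
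\end{proof}

We can now define the objects in the theorems, for real $u'$:
\[
\Crit=\{\beta=\beta_*(u')\},\qquad M_u=M(K_*),\qquad a_*=a(K_*),\qquad\mu(u)=\frac{\dot m_*}{a_*}(\beta-\beta_*).
\]

\begin{lem}\label{lem:obs}
Let $\beta=\beta_*(u')$, and let $O_j$ be the sequence \eqref{eq:obs} for a set $X\in\X$ placed at the origin. There are holomorphic functions $e_X,\lambda_X$ of $u'$ such that
\[
\|O_j-e_X-\lambda_X\psi_1\psi_2(0)\|_{\ell_j}\le C\ell_j^{-3/2}.
\]
\end{lem}

\begin{proof}
Write $O_j=o_j+\lambda_j\psi_1\psi_2(0)+O_j'$, starting with $o_0=\lambda_0=0$. By Lemma \ref{lem:tree} and \eqref{eq:flow}, the right-hand side of \eqref{eq:obs} equals
\[
o_j+\lambda_j\Gamma_j(0,0)_{12}+\lambda_j\psi_1\psi_2(0)+O'',\qquad|O''|_{\ell_j}\le2\|O'_j\|_{\ell_j}+C\ell_j^{-3/2}|\lambda_j| .
\]
Applying Lemma \ref{lem:loc}(2) to $O''$, we get
\[
\|O'_{j+1}\|_{\ell_{j+1}}\le\tfrac12R^{-3/2}\|O'_j\|_{\ell_j}+C\ell_j^{-3/2}|\lambda_j|,\qquad|\lambda_{j+1}-\lambda_j|\le C\ell_j|O''|_{\ell_j}.
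\]
Let $\bar\lambda_j=1+\max_{i\le j}|\lambda_i|$. The first inequality gives $\|O_j'\|_{\ell_j}\le C\ell_j^{-3/2}\bar\lambda_j$. The second then gives $\bar\lambda_{j+1}\le(1+C\ell_j^{-1/2})\bar\lambda_j$. So $\lambda_j$ is bounded, and it converges at the rate $\ell_j^{-1/2}$.

It remains to treat the constants. On the support of $\Gamma_j$, the matrix $K_j+\chi_jD_j$ differs from the linear Taylor term of $K_j$ by $O(\ell_j^{-3/2})$. Hence the symbol $\Gamma_j$ is an odd function plus $O(\ell_j^{1/2})$. Integrating over a region of area $O(\ell_j^{-2})$ gives $\Gamma_j(0,0)=O(\ell_j^{-3/2})$. Thus $|o_{j+1}-o_j|\le C\ell_j^{-3/2}$.
\end{proof}

\section{Proofs of Theorems \ref{thm:critical}, \ref{thm:window} and \ref{thm:corr}}

From now on, $u$ is real, $N$ is as in Proposition \ref{prop:torus}, and $\ell=\ell_N\asymp\delta^{-1+\kappa}$. For an expression on $T$, let $\|F\|_{\rm tot}=\sum|v|h^{|P|}$, summed over \emph{all} its terms. This norm is submultiplicative. The torus is covered by $O((\delta\ell)^{-2})$ squares of side $\ell$, so \eqref{eq:flow} gives
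\begin{equation}\label{eq:total}
\|Q_{D_N}+W_N^T+H_N\|_{\rm tot}\le C\delta^{-2}\ell^{-5/2}\le C\delta^{\frac12-\frac52\kappa}.
\end{equation}

The covariance in \eqref{eq:bracket} has Gram constant $\gamma$, by the computation in the proof of Proposition \ref{prop:flow}. So $|\mathbf EF|\le\|F\|_{\rm tot}$. A letter contains $\psi^0$ with a coefficient of at most $\ell^{1/2}$, so also $|[\psi^0_1\psi^0_2]\mathbf EF(\psi+\psi^0)|\le\ell\|F\|_{\rm tot}$. Together with \eqref{eq:pfbounds}, this shows that in \emph{all four} sectors,
\begin{equation}\label{eq:last}
|\langle F\rangle_{K_N,\chi_N}|\le Ce^{f_0(K_N)|T|}\|F\|_{\rm tot}.
\end{equation}

\begin{proof}[Proof of Theorems \ref{thm:critical} and \ref{thm:window}]
Take $\kappa=\frac1{10}$ and $n=0$, and put $f_{[j]}=g_j+f_0(K_j)$. By Proposition \ref{prop:torus}, \eqref{eq:total}, \eqref{eq:last} and Lemma \ref{lem:det}, uniformly in $u$,
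\begin{equation}\label{eq:Is}
I_s=e^{f_{[N]}|T|}\Big(\Xi_s\Big(\frac{m_N}{a(K_N)\delta};\,\delta M(K_N)\Lambda^\delta\Big)+O(\delta^{1/4})\Big).
\end{equation}

We next identify the bulk factor. By \eqref{eq:step},
\[
f_{[j+1]}-f_{[j]}=e_{j+1}+\frac12\int\log\frac{\det(K_j+\chi_jD_j)}{\det K_j}\,\frac{d^2k}{(2\pi)^2}.
\]
The integrand is supported in $|k|\le2/\ell_j$. Applying \eqref{eq:inverse} to both matrices, we bound its absolute value by
\[
C\|D_j(k)\|/|k|\le C(\ell_j^{-1/2}+\ell_j^{-3/2}/|k|).
\]
So $|f_{[j+1]}-f_{[j]}|\le C\ell_j^{-5/2}$. Hence $f_{[j]}$ has a limit $f_{[\infty]}$, and $|T|(f_{[N]}-f_{[\infty]})=O(\delta^{1/4})$, uniformly in $u$.

Fix $u$ for a moment. By \eqref{eq:flow}, $m_j$ converges at the rate $\ell_j^{-3/2}$, and $\ell^{-3/2}=o(\delta)$. So $m_N/\delta$ tends to $0$, $+\infty$ or $-\infty$. By \eqref{eq:sectors} and \eqref{eq:Is}, $e^{-f_{[\infty]}|T|}Z_{00}$ then tends to $\frac12\sum\Xi_s$, to $1$ or to $2$, respectively. All three limits are positive, so $f_{[\infty]}=f(u)$.

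Now let $u^\delta$ be as in Theorem \ref{thm:window}. By \eqref{eq:near}, $K_N\to K_*$ and $m_N/(a(K_N)\delta)\to m$. Substituting \eqref{eq:Is} into \eqref{eq:sectors} proves Theorem \ref{thm: window_dummy_placeholder}

\end{proof}
\end{document}
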